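\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,framed,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{result}{Result}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{claim}[lemma]{Claim}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\MM}{\mathsf{MM}}
\newcommand{\VC}{\mathsf{VC}}
\newcommand{\ALG}{\mathsf{ALG}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\Ex}{\mathbb{E}}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\score}{score}

\title{Coresets Beyond EDCS: When the $3/2$ Barrier for Matching\\ Can and Cannot Be Broken}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
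Suppose the edges of an $n$-vertex graph are split at random among $k$ machines, and each machine
reports a small summary of its share. Assadi, Bateni, Bernstein, Mirrokni and Stein [SODA 2019]
showed that such \emph{randomized composable coresets} of size $\Ot(n)$ give a
$(3/2+\eps)$-approximation to maximum matching and a $(2+\eps)$-approximation to minimum vertex
cover. We show that whether one can do better depends on the number of machines.
\begin{itemize}
\item For every fixed $k$ and $\eps>0$, matching in general graphs has a $(1+\eps)$-approximate
coreset of size $O(n)$. Both the ratio and the order of the size are optimal.
\item For $(\log\log n)^5\le k\le n/2^{(\log\log n)^2}$, no coreset of size $\Ot(n)$ has ratio
$3/2-\eps$. For $\log^4 n\le k\le n^{1-\Omega(1)}$, this ratio requires size
$n^{1+\Omega(1/\log\log n)}$. These bounds are unconditional and hold for all simultaneous
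protocols with public randomness.
\item For $k$ above a constant, a $(2-\eps)$-approximate coreset for vertex cover, in the usual
format of fixed vertices plus a subgraph, needs the trivial size $\Omega(n^2/k)$.
\end{itemize}
\end{abstract}

\section{Introduction}

A simple way to process a graph that does not fit on one machine is to scatter its edges at random,
let every machine compress its share, and solve the problem on the union of the compressed pieces.
The machines never talk to each other, so one compression scheme serves several models of
computation at once. Assadi, Bateni, Bernstein, Mirrokni and Stein~\cite{ABBMS} showed that the edge
degree constrained subgraph (EDCS) of~\cite{BS15} is such a scheme. Their main result is that
$\Ot(n)$ edges per machine give a $(3/2+\eps)$-approximate matching and a $(2+\eps)$-approximate
vertex cover, for any number of machines.

To our knowledge neither ratio has been improved, and no lower bound has excluded a ratio of
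$1+\eps$. In the neighboring model of random-order streams, the ratio $3/2$ for matching was first
beaten in~\cite{AB21a}, and Farhadi, Hajiaghayi and Mahdavi~\cite{FHM} recently reached $1+\eps$.
It is natural to expect the same for coresets. We prove that this is true for every fixed number of
machines, and false for almost all of the remaining range.

\subsection{Randomized Composable Coresets}

A \emph{random $k$-partition} of $G(V,E)$ gives each edge an independent uniform \emph{owner} in
$[k]$. The edges owned by machine $i$ form the graph $G^{(i)}$.

\begin{definition}[\cite{MZ15,AK17}]\label{def:coreset}
Let $\ALG$ map every graph to a subgraph with at most $s$ edges. It is an
\emph{$\alpha$-approximate randomized coreset of size $s$} for matching if, for every $G$, with high
probability $\bigcup_i\ALG(G^{(i)})$ contains an $\alpha$-approximate maximum matching of $G$. The
algorithm may know $n$ and $k$ and may use private coins.
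\end{definition}

A \emph{simultaneous protocol} is more general. The machines share random bits, and each sends an
arbitrary $s$-bit message to a coordinator. The coordinator must output an $\alpha$-approximate
maximum matching of $G$ with probability at least $2/3$ over the partition and the coins.

\subsection{First Result: A $(1+\eps)$-Approximate Coreset}

\begin{result}\label{res:upper}
For every fixed $k$ and $\eps>0$, maximum matching has a $(1+\eps)$-approximate randomized coreset
of size $O(n)$.
\end{result}

For fixed $k$, this improves both the ratio and the size in~\cite{ABBMS}. Size $\Omega(n)$ is needed
for any constant ratio~\cite{AK17} once $k$ is large enough, and for a ratio near $1$ it is needed
already when $G$ is a perfect matching. We are not aware of an earlier coreset or simultaneous
protocol of near-linear size with ratio below $3/2$ for any $k\ge2$. The streaming algorithm
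of~\cite{FHM} does not give one directly, because it applies a single learned rule to all later
edges, while our machines must learn separately.

The result concerns size only. Our algorithm takes exponential time, and the constant in $O(n)$
grows very quickly with $k$ and $1/\eps$. The next result shows that this constant must be at least
$2^{k^{1/5}}$ for large $k$.

\subsection{Second Result: EDCS Is Optimal for Many Machines}

One would like Result~\ref{res:upper} to hold with size $\Ot(n)$ for all $k$. It fails as badly as
the upper bound of~\cite{ABBMS} allows.

\begin{result}\label{res:lower}
Fix $\eps>0$ and suppose $\Lambda:=\min\{n/k,\,2^{k^{1/4}}\}$ exceeds a constant. Every
$(3/2-\eps)$-approximate coreset or simultaneous protocol for matching has size
$n\cdot\Lambda^{\Omega(1/\log\log\Lambda)}$, even on bipartite graphs. Every $(2-\eps)$-approximate
coreset for vertex cover has size $\Omega(n^2/k)$.
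\end{result}

\paragraph{First implication: the optimal ratio.}
The infimum of the ratios achievable for matching with size $\Ot(n)$ is now known for almost all $k$:
\begin{center}
\begin{tabular}{lll}
\hline
Number of machines & Ratio & Source\\ \hline
$k=O(1)$ & $1$ & Result~\ref{res:upper}\\
$(\log\log n)^5\le k\le n/2^{(\log\log n)^2}$ & $3/2$ & \cite{ABBMS} and Result~\ref{res:lower}\\
$k\ge n/\mathrm{polylog}(n)$ & $1$ & send every edge\\ \hline
\end{tabular}
\end{center}
The two narrow windows between these rows remain open.

\paragraph{Second implication: coresets versus streams.}
The streaming and two-round massively parallel algorithms of~\cite{ABBMS} use $k\approx\sqrt n$ on
dense graphs. For this $k$, beating $3/2$ takes size $n^{1+\Omega(1/\log\log n)}$. Together
with~\cite{FHM}, this separates simultaneous protocols on random partitions from random-order
streams.

The vertex cover bound is narrower in scope than the matching bound. It concerns coresets of the
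kind built in~\cite{AK17,ABBMS} (Definition~\ref{def:vc}), with no shared randomness. We do not
claim it for general protocols.

\subsection{Our Techniques}

For Result~\ref{res:upper}, each machine uses a few of its edges to learn a \emph{filter}, a set of
vertex pairs that contains only $O(n)$ edges of $G$. It then reports those of its edges that pass
the filter. It is not enough for each filter to preserve a large matching, since pieces of $k$
different matchings need not fit together. We ask instead that it preserve the maximum of a
\emph{strongly concave} function on the matching polytope. All near-maximizers of such a function
are close to one another, so the machines agree without communicating.

For the matching bound in Result~\ref{res:lower}, we start from a Ruzsa--Szemer\'edi graph in which
one secret induced matching matters, as in~\cite{GKK12}. The usual construction attaches pendant
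edges to the vertices outside this matching, and a random sample of those edges reveals the secret.
We cancel this signal with a few vertices of polylogarithmic degree whose neighborhoods are slightly
biased. The biases come from a polynomial with a high-order zero at $1$. The vertex cover bound is a
continuity argument: the machines cannot agree on which side of a bipartite graph to take.

\paragraph{Comparison of techniques.}
Our filter has the same outline as the algorithm of~\cite{FHM}. Both add edges that violate local
dual prices, in a constant number of stages, and both estimate local information about a partly
seen subgraph from a sample. The concave objective and the composition argument are new here. We
also implement the stages differently, using a small family of candidates in the spirit of graph
containers~\cite{KW82}, built by the correlation rounding of~\cite{RT12}. Our extrapolation from
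samples is akin to lossy population recovery~\cite{MS13}. Our treatment of odd sets is familiar
from stochastic matching~\cite{BFHR19}.

Assadi and Behnezhad~\cite{AB21a} hid an induced matching from a random sample using XOR gadgets.
Those gadgets inflate the optimum, so they only exclude ratios of the form $1+O(1/\log n)$. Our
gadget leaves the optimum almost unchanged. It uses moment matching, as do the lower bounds for
support size estimation~\cite{RRSS09}. To reach large $k$, we combine it with the idea
of~\cite{AK17} of masking matching edges by vertices of degree about $k$.

\subsection{Related Work}

Kapralov, Maystre and Tardos~\cite{KMT21} gave a $(2+o(1))$-approximate coreset with $n-1$ edges for
bipartite matching. Weighted matching was studied in~\cite{ABM19}. For \emph{one-way} communication
between two parties on a random partition, ratios below $3/2$ appear in~\cite{AB21b,AzB23}.
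Bernstein~\cite{B20} used an EDCS to filter a random-order stream with ratio $3/2+\eps$ in $\Ot(n)$
space. For adversarial streams, the ratio $2$ is now known to be optimal~\cite{AJX26}.

\section{Preliminaries}

\paragraph{Notation.}
We write $\MM(G)$ and $\VC(G)$ for the sizes of a maximum matching and a minimum vertex cover. We
identify subgraphs with edge sets and matchings with indicator vectors. The convex hull of the
matchings of $G$ is $\PP(G)$. For a nonnegative vector $x$, $|x|$ is the sum of its entries. For a
vector on the edges, $x(v)$ is its sum over the edges at $v$, and $x(F)$ is its sum over an edge set
$F$. The Euclidean norm is $\|\cdot\|$. We put $a_+:=\max\{a,0\}$, and $\clip(a)$ is the point of
$[-1,1]$ nearest to $a$. The symbol $\log$ has base $2$. A \emph{$p$-sample} of a set keeps each
element independently with probability $p$.

\paragraph{Standard inequalities.}
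McDiarmid's inequality states that if $f$ is a function of independent variables, and the $i$th
variable can change $f$ by at most $c_i$, then
$\Pr[|f-\Ex f|\ge a]\le2\exp(-2a^2/\sum_ic_i^2)$. Projected online gradient descent with step
$\alpha$ on convex functions $f_t$ satisfies, for every feasible $u$~\cite{Z03},
\begin{equation}\label{eq:ogd}
\sum_t\big(f_t(u_t)-f_t(u)\big)\le\frac{\|u_1-u\|^2}{2\alpha}+\frac\alpha2\sum_t\|\nabla f_t(u_t)\|^2 .
\end{equation}

\subsection{Facts About Matchings}

\begin{proposition}\label{prop:round}
Let $G$ be a simple graph, $x\in\PP(G)$ and $\eta\in(0,1/2)$. Suppose $0\le z_e\le x_e+\eta^2$ for
every edge and $z(v)\le1+\eta$ for every vertex. Then $(1-2\eta)z\in\PP(G)$.
\end{proposition}
\begin{proof}
Consider a set of $2b+1$ vertices. If $2b+1\le1/\eta$, the weight of $z$ inside it is at most
$b+\eta^2b(2b+1)\le(1+\eta)b$. Otherwise the weight is at most
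$(1+\eta)(2b+1)/2\le\frac{1+\eta}{1-\eta}b$. Since $1-2\eta\le\frac{1-\eta}{1+\eta}$, the vector
$(1-2\eta)z$ satisfies the degree and odd-set constraints that describe $\PP(G)$~\cite{E65}.
\end{proof}

A rule is \emph{$\rho$-local} if its output at a vertex depends only on the ball of radius $\rho$
around it, including the names, weights and random bits found there.

\begin{proposition}[\cite{NO08}; see {\cite[Section 3.2]{FHM}} for weights]\label{prop:local}
For all $\Delta$ and $\eta>0$ there is an $O_{\Delta,\eta}(1)$-local rule, using independent random
bits at the vertices, with the following property. On any $\nu$-vertex multigraph with degrees at
most $\Delta$ and edge weights at most $1$, it outputs a matching. With probability
$1-e^{-\Omega(\nu)}$, the weight of this matching is within $\eta\nu$ of the maximum.
\end{proposition}

To get this form from the version for bounded integer weights, round the weights down, drop the
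nonpositive ones, and keep the heaviest of any parallel edges. The tail bound follows from
McDiarmid's inequality over the vertices.

\begin{proposition}[\cite{GKK12}, building on \cite{FLNRRS}]\label{prop:rs}
For every $\delta>0$ and all large $N$, there is a bipartite graph with $N$ vertices on each side
whose edges are partitioned into $t=N^{\Omega_\delta(1/\log\log N)}$ induced matchings, each of size
between $(1/2-\delta)N$ and $N/2$.
\end{proposition}

\section{Learning a Filter from a Sample}\label{sec:filter}

Let $\mu:=\MM(G)$. For a parameter $\lambda\in(0,1/2]$, define
\[
\varphi(x):=|x|-\lambda\|x\|^2,\qquad \Phi(G):=\max_{x\in\PP(G)}\varphi(x)\ \ge\ (1-\lambda)\mu .
\]
On vectors with entries in $[0,1]$, the function $\varphi$ is $1$-Lipschitz in the $\ell_1$ norm. In
this section and the next, all accuracy parameters are constants, $\mu$ is large, and ``w.h.p.''
means with probability $1-e^{-\Omega(\mu)}$.

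\begin{lemma}[Filter Lemma]\label{lem:filter}
For all $p_0,\zeta\in(0,1)$ and $\lambda\in(0,1/2]$, there are a constant $D$ and a randomized
procedure with the following guarantee. Given $V$, a $p_0$-sample of $E$ and an integer
$r\in[\mu,2\mu]$, it outputs a set $\FF$ of vertex pairs such that w.h.p.
\[
|E\cap\FF|\le Dr\qquad\text{and}\qquad\Phi(E\cap\FF)\ge\Phi(G)-\zeta\mu .
\]
\end{lemma}

We begin with a standard contraction. Let $h$ be a random map from $V$ to a set $U$ of
$\nu:=\lceil16r/\zeta\rceil$ \emph{buckets}. Let $G_h$ be the resulting multigraph on $U$, with
loops discarded. Edges keep their identities, so a matching of $G_h$ is also a matching of $G$.

\begin{claim}\label{clm:hash}
W.h.p., $\Phi(G_h)\ge\Phi(G)-\zeta\mu/2$.
\end{claim}
\begin{proof}
Write a maximizer $x$ for $G$ as a convex combination of matchings. From each matching, delete every
edge with an endpoint that shares its bucket with another matched vertex. This gives a point of
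$\PP(G_h)$. Its expected $\ell_1$ distance from $x$ is at most $(2\mu)^2/\nu\le\zeta\mu/4$. Changing
$h(v)$ changes the distance by at most $3x(v)$, and $\sum_vx(v)^2\le2\mu$. Apply McDiarmid's
inequality.
\end{proof}

We fix $h$, and from now on the endpoints of an edge are its buckets. Let $\eta=1/g$ for a large
integer $g$. It suffices to achieve $\Phi(E\cap\FF)\ge\Phi(G_h)-O(\eta\nu)$ with an absolute
implied constant, because we may then take $\eta$ to be a small multiple of $\zeta^2$.

\subsection{A Small Family of Hints}

A \emph{labeling} is a map $\ell:U\to\{0,\dots,g\}$. A pair $uv$ is \emph{$\ell$-light} if
$\ell(u)+\ell(v)<g$. We want to collect light edges for a labeling $\ell$ that we cannot see. A
\emph{hint} is a pair $(a,M)$ of a labeling and a matching of $G_h$. With $\theta:=\eta/(g+1)$ and
$\kappa_0:=4/\theta^2$, let
\[
\score_\ell(a,M):=\kappa_0\cdot\#\{e\in M: e\text{ is $\ell$-light}\}-\#\{v:\ell(v)<a(v)\}.
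\]
If the score is not very negative, then either $M$ has many light edges, or $a$ bounds $\ell$ from
below almost everywhere.

\begin{lemma}\label{lem:hints}
For every $\gamma>0$ there is $D'=D'(\eta,\gamma)$ such that the following holds for large $\nu$.
Every $Z\subseteq G_h$ has a family of at most $e^{\gamma\nu}$ hints $(a,M)$ with $M\subseteq Z$,
depending only on $Z$, such that:
\begin{enumerate}
\item for each hint, at most $D'\nu$ pairs of buckets are $a$-light and adjacent in $Z$;
\item for every labeling $\ell$, some hint has $\score_\ell\ge-2\eta\nu$.
\end{enumerate}
\end{lemma}
\begin{proof}
We show that for any nonempty set of labelings, some hint with the first property has score at least
$-2\eta\nu$ on an $\Omega(e^{-\gamma\nu/2})$ fraction of the set. Choosing such hints greedily covers
all $(g+1)^\nu$ labelings with $O(\nu e^{\gamma\nu/2})\le e^{\gamma\nu}$ hints.

Let $\ell$ be uniform on the set, and put $\gamma':=\gamma/(2\ln(g+1))$. For independent uniform
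buckets $u,v_1,v_2,\dots$, the chain rule for mutual information (in nats) gives
\[
\sum_{j=1}^{\lceil\gamma'\nu\rceil}\Ex\, I\big(\ell(u);\ell(v_j)\mid\ell(v_1),\dots,\ell(v_{j-1})\big)\le\ln(g+1).
\]
So some set $S$ of at most $\gamma'\nu$ buckets has
$\sum_{u,v}I(\ell(u);\ell(v)\mid\ell|_S)\le\nu\ln(g+1)/\gamma'$. The restriction $\ell|_S$ takes at
most $e^{\gamma\nu/2}$ values. By Markov's inequality, it has a value of probability at least
$e^{-\gamma\nu/2}/2$ conditioned on which
\[
\sum_{u,v}I(\ell(u);\ell(v))\le2\nu\ln(g+1)/\gamma' .
\]
We condition on this value.

Let $a(v)$ be the least label that $\ell(v)$ takes with probability at least $\theta$. Then
$\Pr[\ell(v)<a(v)]\le\eta$. Call a pair $uv$ \emph{correlated} if
$\Pr[\ell(u)=a(u),\,\ell(v)=a(v)]<\theta^2/2$. By Pinsker's inequality, such a pair has mutual
information at least $\theta^4/2$. Hence there are at most $D'\nu$ correlated pairs, for a constant
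$D'$.

Let $M$ be a maximal matching among the edges of $Z$ that are $a$-light and not correlated. Then
raise $a$ to $g$ on the endpoints of $M$. Every edge of $Z$ that is still $a$-light is correlated,
which proves the first property. Moreover,
\[
\Ex\score_\ell(a,M)\ge\kappa_0\theta^2|M|/2-2|M|-\eta\nu=-\eta\nu .
\]
The score never exceeds $\kappa_0\nu$. It is therefore at least $-2\eta\nu$ with conditional
probability at least $\eta/(\kappa_0+2\eta)$.
\end{proof}

\subsection{Estimating Scores in Sampled Subgraphs}

Let $H\subseteq G_h$ be a set of colored edges. We write $H^\circ$ for the set of edges of $H$ that
meet no other edge of $H$ of the same color. With $\Delta$ colors, $H^\circ$ has maximum degree at
most $\Delta$.

\begin{lemma}\label{lem:estimate}
For all $p,\rho,\Delta,D''$ there is $\gamma=\gamma(\eta,p,\rho,\Delta,D'')>0$ such that the
following holds. Let $H$ have at most $D''\nu$ edges and $\Delta$ colors. Let $\ell$ be the output
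on $H^\circ$ of a known deterministic $\rho$-local rule. For any fixed hint, a $p$-sample of $H$
suffices to estimate $\score_\ell$ within $\eta\nu$, with failure probability at most
$2e^{-2\gamma\nu}$.
\end{lemma}
\begin{proof}
For $H'\subseteq H$, let $s(H')$ be the score of the hint when the rule is run on $(H')^\circ$. This
is a linear combination, with total absolute weight at most $(\kappa_0+1)\nu$, of Boolean functions
$f(H')$ that each depend on one or two labels. Fix such an $f$. For a $q$-sample $H_q$ of $H$,
consider the polynomial
\[
F(q):=\Ex f(H_q)=\sum_j\alpha_j(1-q)^j .
\]
We want $F(1)=\alpha_0$, but we can only sample at rates $q\le p$. Put $\beta:=1-p/4$ and
$\|F\|_\beta:=\sum_j|\alpha_j|\beta^j$. This norm on polynomials is submultiplicative.

We first bound $\|F\|_\beta$ independently of the degrees in $H$. The function $f$ has a decision
tree of depth $R=R(\rho,\Delta)$ with the following queries. A query names a bucket and a color. It
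returns the edge of $H'$ of that color at that bucket if there is exactly one, and $\bot$ otherwise.
These queries suffice to explore $(H')^\circ$, whose edges are those returned at both endpoints. If
the query at a node concerns $d$ edges of $H$, then the function computed at that node is
\[
f_\bot+\sum_{e}\mathbf 1[\text{the answer is }e]\,(f_e-f_\bot),
\]
where $e$ ranges over these $d$ edges and $f_e,f_\bot$ are the functions at the children.

Expand this recursively. At each node on its path, a term either skips the query, or picks one of
the $d$ edges and one of two children. Suppose a term picks edges at queries concerning
$d_1,\dots,d_i$ edges. Its expectation is $0$ or $\pm q^a(1-q)^b$, where $a\le i$ and
$b\ge\max_j(d_j-1)\ge\sum_j(d_j-1)/R$. Since $\|q\|_\beta\le2$, the norm of this expectation is at
most $\prod_j2\beta^{(d_j-1)/R}$. Summing from the leaves upwards gives
\[
\|F\|_\beta\le K:=\Big(1+\max_{d\ge1}4d\beta^{(d-1)/R}\Big)^R .
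\]

Next we extrapolate. For $q\in[p/2,p]$, the sequence $\big(((1-q)/\beta)^j\big)_{j\ge0}$ lies in
$\ell_1$. These sequences span a dense subspace of $\ell_1$. Indeed, a bounded sequence that
annihilates all of them defines a power series vanishing on an interval, and so is zero. Hence there
are finitely many $q_i\in[p/2,p]$ and reals $c_i$, depending only on $\eta,p,K$, with
\[
\sum_{j\ge0}\Big|\sum_ic_i\Big(\frac{1-q_i}{\beta}\Big)^j-\mathbf 1[j=0]\Big|\le\frac{\eta}{2K(\kappa_0+1)} .
\]
As $|\alpha_j|\beta^j\le K$, it follows that $|\sum_ic_iF(q_i)-F(1)|\le\eta/(2\kappa_0+2)$.

The estimator is $\sum_ic_i\,s(H_{q_i})$, where each $H_{q_i}$ is subsampled from the given sample.
Its bias is at most $\eta\nu/2$. Adding or deleting one edge of $H'$ changes at most three edges of
$(H')^\circ$. This changes $O(1)$ labels, and hence changes $s(H')$ by $O(1)$. McDiarmid's inequality
over the at most $D''\nu$ edges completes the proof.
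\end{proof}

\subsection{Proof of the Filter Lemma}

Set $\kappa:=(1+\kappa_0)/\eta$, $T:=\lceil\kappa^4/\eta^2\rceil$ and $\alpha:=T^{-1/2}$. Define $p$
by $1-(1-p)^{2T}=p_0$. Give each sampled edge an independent $p$-sample of $[2T]$, conditioned on
being nonempty. This turns the input into $2T$ independent $p$-samples $Z_1,Z_1',\dots,Z_T,Z_T'$ of
$G_h$.

Stage $t$ creates a colored set $\FF_t$ of pairs from $V$, disjoint from the union $\FF_{<t}$ of the
earlier sets. Write $H_t:=E\cap\FF_t$ and $H_{<t}:=E\cap\FF_{<t}$. We also maintain prices
$y_t\in[0,1]^U$ and an edge vector $w_t$, starting from $y_1=0$ and $w_1=0$. Put
\[
\ell_t(v):=\lceil g\,y_t(v)\rceil,\qquad \sigma_t(uv):=1-y_t(u)-y_t(v).
\]
The procedure does not know $y_t$ or $w_t$. It only knows a local rule that would compute them from
$H_{<t}^\circ$.

\begin{framed}
\noindent\textbf{Stage $t$ of the filter procedure.} The final output is
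$\FF:=\FF_1\cup\dots\cup\FF_T$.
\begin{enumerate}
\item Let $\gamma$ be given by Lemma~\ref{lem:estimate} for $H_{<t}$ and $\ell_t$. Apply
Lemma~\ref{lem:hints} with this $\gamma$ to $Z:=Z_t\setminus\FF_{<t}$. Using $Z_t'\cap\FF_{<t}$,
select the hint $(a,M)$ with the largest estimate of $\score_{\ell_t}$.
\item Put $M$ in $\FF_t$. For each $a$-light pair of distinct buckets, add one edge of $Z$ joining
them if there is one. If there is none, add all pairs of $V$ outside $\FF_{<t}$ that join them.
\item Color the pairs of $\FF_t$ independently and uniformly with $\Delta_t$ new colors.
\item Fix fresh random bits for two uses of Proposition~\ref{prop:local} with accuracy
$\eta/\kappa$. They define a matching $N_t\subseteq H_{<t}^\circ$ for the weights
$\sigma_t-2\lambda w_t$, and a matching $M_t\subseteq H_t^\circ$ for the weights $\sigma_t$. Define
$w_{t+1}:=(1-\alpha)w_t+\alpha N_t$. Define $y_{t+1}(v)$ as the point of $[0,1]$ nearest to
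$y_t(v)+\alpha\big(N_t(v)+\kappa M_t(v)-1\big)$.
\end{enumerate}
\end{framed}

Step 4 only composes local rules on graphs of bounded degree, so the rule for $y_{t+1}$ and
$w_{t+1}$ is again local. The constants are chosen in order. The earlier stages determine $\gamma$,
then $\gamma$ determines $D_t$ below, and $D_t$ determines $\Delta_t$. When we analyze stage $t$, we
condition on the earlier stages and on their success.

\begin{claim}\label{clm:sparse}
There is a constant $D_t$ such that w.h.p.\ $|H_t|\le D_t\nu$.
\end{claim}
\begin{proof}
Fix a labeling $a$. Consider an $a$-light pair of buckets joined by $j$ edges of
$G_h\setminus H_{<t}$. Let $Y$ indicate that one of these edges is in $Z$, and let $X:=j(1-Y)$. With
$u:=(1-p)^j$, we have $\Ex e^{pX/2-Y}\le\sqrt u+(1-u)/e\le1$. Different pairs are independent. By
Markov's inequality and a union bound, with probability $1-e^{-\nu}$ every labeling $a$ satisfies
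\[
\tfrac p2\textstyle\sum X\le\sum Y+\nu\,(1+\ln(g+1)).
\]
For the selected hint, $\sum Y\le D'\nu$ and $|H_t|\le\nu+\sum Y+\sum X$.
\end{proof}

\begin{claim}\label{clm:color}
If $\Delta_t$ is a large enough constant, then any $x\in\PP(G_h)$ fixed before Step 3 w.h.p.\ has
$x(H_t\setminus H_t^\circ)\le\eta\nu/(\kappa T)$.
\end{claim}
\begin{proof}
At most $2D_t\nu/d$ buckets have degree above $d$ in $H_t$. An edge that avoids them is lost with
probability at most $2d/\Delta_t$. So the expected loss is at most $(2D_t/d+d/\Delta_t)\nu$. Take $d$
large, and then $\Delta_t$ large. Recoloring one edge changes the loss by $O(1)$, so McDiarmid's
inequality applies.
\end{proof}

We measure progress with the functions
\[
\LL_t(y,w):=|y|+\lambda\|w\|^2-2\lambda\langle w,N_t\rangle+\sum_{e=uv}(N_t+\kappa M_t)_e\,\big(1-y(u)-y(v)\big).
\]

\begin{claim}\label{clm:progress}
W.h.p., $\LL_t(y_t,w_t)\ge\Phi(G_h)-9\eta\nu$.
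\end{claim}
\begin{proof}
Let $x$ be a fixed maximizer for $G_h$. Since $x(v)\le1$ and $\|x-w_t\|^2\ge0$,
\begin{equation}\label{eq:dual}
\Phi(G_h)\le|y_t|+\lambda\|w_t\|^2+\sum_ex_e\big(\sigma_t(e)-2\lambda w_t(e)\big).
\end{equation}
By Claim~\ref{clm:color}, $x$ has weight at most $\eta\nu$ on $H_{<t}\setminus H_{<t}^\circ$. So the
edges of $H_{<t}$ contribute at most $(\sigma_t-2\lambda w_t)(N_t)+2\eta\nu$ to the sum.

For the other edges, let $b$ be the size of a largest matching of $\ell_t$-light edges in $H_t$. The
family of hints is independent of $Z_t'$. By a union bound, w.h.p.\ all estimates in Step 1 are
accurate, and then the selected hint has score at least $-4\eta\nu$. As $M\subseteq H_t$, at most
$\kappa_0b+4\eta\nu$ buckets have $\ell_t(v)<a(v)$. An $\ell_t$-light edge outside $H_{<t}$ that
avoids these buckets is $a$-light, so it or a parallel edge lies in $H_t$. Therefore every matching
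of $\ell_t$-light edges outside $H_{<t}$ has size at most $(1+\kappa_0)b+4\eta\nu$. An edge that is
not $\ell_t$-light has $\sigma_t(e)<2\eta$. Thus the edges outside $H_{<t}$ contribute at most
$(1+\kappa_0)b+5\eta\nu$ to the sum.

Finally, every $\ell_t$-light edge has $\sigma_t(e)\ge\eta$. Applying Claim~\ref{clm:color} to the
matching of size $b$ gives
\[
\kappa\,\sigma_t(M_t)\ge\kappa\eta\Big(b-\frac{\eta\nu}{\kappa T}\Big)-\eta\nu\ge(1+\kappa_0)b-2\eta\nu .
\]
Substituting these bounds in~\eqref{eq:dual} proves the claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:filter}]
Claim~\ref{clm:sparse} gives the size bound. Let $\bar N$ and $\bar M$ be the averages of the $N_t$
and the $M_t$, and put $z:=\bar N+\kappa\bar M$.

Each $\LL_t$ is an affine function of $y$ plus a convex function of $w$. Step 4 is online gradient
descent on these two parts, with steps $\alpha$ and $\alpha/(2\lambda)$. The squared gradients are at
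most $\kappa^2\nu$ and $4\lambda^2\nu$. We compare with $w=\bar N$ and $y(v)=\mathbf 1[z(v)>1]$.
By~\eqref{eq:ogd}, the average regret is $O(\kappa^2\nu/\sqrt T)=O(\eta\nu)$. With
Claim~\ref{clm:progress}, this gives
\[
|z|-\sum_{v\in U}(z(v)-1)_+-\lambda\|\bar N\|^2=\frac1T\sum_t\LL_t(y,w)\ge\Phi(G_h)-O(\eta\nu).
\]

Decrease $z$ to a vector $z'\ge0$ with load at most $1$ on every bucket, losing total weight at most
$\sum_v(z(v)-1)_+$. The matchings $M_t$ are edge-disjoint, so
$z'_e\le\bar N_e+\kappa/T\le\bar N_e+\eta^2$. Hence $\|z'\|^2\le\|\bar N\|^2+\eta^2\nu$, and
$\varphi(z')\ge\Phi(G_h)-O(\eta\nu)$. Now apply Proposition~\ref{prop:round} in the original simple
graph $G$, where $\bar N\in\PP(G)$. It gives $(1-2\eta)z'\in\PP(G)$. This vector is supported on
$E\cap\FF$, and the scaling costs at most $\eta\nu$.
\end{proof}

\section{A $(1+\eps)$-Approximation Coreset for Matching}

The following theorem formalizes Result~\ref{res:upper}.

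\begin{theorem}\label{thm:upper}
For every $k$ and $\eps>0$, maximum matching in general graphs has a $(1+\eps)$-approximate
randomized coreset of size $O_{k,\eps}(n)$. It fails with probability
$e^{-\Omega_{k,\eps}(\sqrt n)}$.
\end{theorem}

We may assume $\eps<1/10$. We use Lemma~\ref{lem:filter} with $p_0=\eps/k$, $\lambda=\eps$ and
$\zeta=\eps^4$.

\begin{framed}
\noindent\textbf{The coreset of machine $i$.}
\begin{enumerate}
\item Let $b:=\lfloor2\sqrt n\rfloor+1$. If $G^{(i)}$ has a matching with $b$ edges, report it.
Otherwise take a vertex cover of fewer than $2b$ vertices, and report $b$ edges at each of them (or
all its edges, if it has fewer).
\item Let the \emph{training set} $S_i$ be an $\eps$-sample of $G^{(i)}$. For each power of two
$r\le n$, compute a filter from $S_i$ and $r$. Report the edges of $G^{(i)}$ in this filter if there
are at most $Dr$ of them.
\end{enumerate}
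\end{framed}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
The size is at most $2b^2+2Dn=O(n)$.

Suppose first that $\mu\le\sqrt n$. If an edge of $G^{(i)}$ avoids a given set of at most $2\sqrt n$
vertices, then so does some edge reported in Step 1. We can therefore replace the edges of a maximum
matching by reported edges, one at a time. In this case the coreset is exact.

Now let $\mu>\sqrt n$, and fix a power of two $r\in[\mu,2\mu]$. Let $\FF^i$ be the filter of machine
$i$ for this $r$, and let $x^i$ maximize $\varphi$ over $\PP(E\cap\FF^i)$. W.h.p., every machine
reports all of $G^{(i)}\cap\FF^i$ and has $\varphi(x^i)\ge\Phi(G)-\eps^4\mu$. The average $\bar x$ of
the $x^i$ lies in $\PP(G)$, so
\begin{equation}\label{eq:close}
\frac1k\sum_i\|x^i-\bar x\|^2=\frac1\lambda\Big(\varphi(\bar x)-\frac1k\sum_i\varphi(x^i)\Big)\le\eps^3\mu .
\end{equation}
The vector $x^i$ is determined by $S_i$ and the coins of the filter procedure. Given these, each edge
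outside $S_i$ lies in another training set independently with probability at most $\eps$. By a
Chernoff bound, w.h.p.\ $x^i(\bigcup_{j\ne i}S_j)\le2\eps\mu$ for every $i$.

Condition on training sets and filters with all these properties. The remaining edges still have
independent uniform owners. For an edge $e$ owned by $i$, put $z_e:=x^i_e/k$ if $e\in S_i$, and
$z_e:=x^i_e$ otherwise. Then $z$ is supported on reported edges and has independent entries. Also
$\Ex z\le\bar x$ and $\Ex|z|\ge|\bar x|-2\eps\mu\ge(1-4\eps)\mu$. By~\eqref{eq:close},
$\sum_e\mathrm{Var}(z_e)\le\eps^3\mu$. Define
\[
\Psi:=|z|-\sum_e(z_e-\bar x_e-\eps^2)_+-\sum_v(z(v)-1-\eps)_+ .
\]
For any random variable $X$ and $c>0$, we have $\Ex(X-\Ex X-c)_+\le\mathrm{Var}(X)/(4c)$. Hence
\[
\Ex\Psi\ge(1-4\eps)\mu-\frac{\eps^3\mu}{4\eps^2}-\frac{2\eps^3\mu}{4\eps}\ge(1-5\eps)\mu .
\]
The owner of $e$ can change $\Psi$ by at most $4\max_ix^i_e$, and the squares of these bounds sum to
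at most $16k\mu$. So w.h.p.\ $\Psi\ge(1-6\eps)\mu$.

Removing the excess on edges and then on vertices leaves a vector $z'\le z$ with $|z'|\ge\Psi$. It
satisfies the hypotheses of Proposition~\ref{prop:round} with $x=\bar x$ and $\eta=\eps$. The
reported edges thus contain a matching of size at least $(1-2\eps)\Psi\ge(1-8\eps)\mu$. Rescaling
$\eps$ completes the proof.
\end{proof}

\section{A Lower Bound for Matching}

We now prove the first part of Result~\ref{res:lower}.

\begin{theorem}\label{thm:lower}
For every $\eps\in(0,1/2)$ there are $c,C>0$ such that the following holds whenever
$\Lambda:=\min\{n/k,\,2^{k^{1/4}}\}\ge C$. Every $(3/2-\eps)$-approximate simultaneous protocol for
matching on randomly $k$-partitioned $n$-vertex bipartite graphs needs messages of at least
$n\cdot\Lambda^{c/\log\log\Lambda}$ bits. Every $(3/2-\eps)$-approximate randomized coreset needs at
least this many edges.
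\end{theorem}

Throughout this section, $\delta\le\eps/100$ is a constant with $1/\delta$ an integer, and
asymptotics are as $\Lambda\to\infty$. We write $p:=1/k$ and
$b(\sigma,j):=\binom\sigma jp^j(1-p)^{\sigma-j}$.

\subsection{Hiding Lemma}

Call $\chi:[m]\to\{\pm1\}$ \emph{balanced} if its values sum to zero, and put
$\chi(A):=\sum_{v\in A}\chi(v)$. We construct a random neighborhood that is usually a single positive
vertex, although a sample of it says almost nothing about $\chi$.

\begin{lemma}[Hiding Lemma]\label{lem:hide}
Let $m$ be even and large, and let $k\ge(\log m)^{7/2}$. For each balanced $\chi$ there is a
distribution $\DD_\chi$ on subsets of $[m]$ such that:
\begin{enumerate}
\item $\DD_\chi$ is a mixture that gives weight $1-\delta^2$ to a uniform singleton from
$\chi^{-1}(1)$;
\item the laws of a $p$-sample of $A\sim\DD_\chi$, for any two balanced $\chi$, are within total
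variation distance $m^{-2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $L:=\lceil\log m\rceil$ and $S:=\lceil(\log m)^{5/4}\rceil$. For $0\le i\le L$, let
$\sigma_i:=1+Si^2$. Put $a_0:=1$ and $a_i:=2(-1)^i\binom{2L}{L+i}/\binom{2L}{L}$ for $i\ge1$, so that
$|a_i|\le2$. The polynomial
\[
P(x):=\sum_{i=0}^La_ix^{\sigma_i-1}
\]
has a zero of order at least $L$ at $1$. Indeed, $(x\frac{d}{dx})^jP$ at $x=1$ is a multiple of
$\sum_{i=-L}^L(-1)^i\binom{2L}{L+i}i^{2j}$. This is a finite difference of order $2L$ of a polynomial
of degree $2j$, so it vanishes for $j<L$.

\emph{The distribution.} Let $\pi_0:=1-\delta^2$, and let $\pi_1,\dots,\pi_L$ be proportional to
$1/i$ with sum $\delta^2$. Define $c_i$ by
\begin{equation}\label{eq:bias}
\pi_i\,c_i\,\sigma_i\,(m-\sigma_i)=\pi_0\,(m-1)\,a_i .
\end{equation}
To draw from $\DD_\chi$, pick $i$ with probability $\pi_i$. Then pick a $\sigma_i$-subset $A$ with
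density $1+\clip(c_i\chi(A))$ relative to the uniform distribution. This is a probability density,
because $\chi(A)$ is symmetric about $0$ for uniform $A$. Since $c_0=\sigma_0=1$, the first property
holds.

\emph{Removing the clip.} For $i\ge1$ we have $|c_i|\sigma_i\le4/\pi_i\le m$, and so
\[
c_i^2\sigma_i\le\frac{16}{\pi_i^2\sigma_i}=O\Big(\frac{\log^2L}{S}\Big)=o\Big(\frac1{\log m}\Big).
\]
By Hoeffding's bound for sampling without replacement~\cite{H63}, a uniform $A$ has $|c_i\chi(A)|>1$
with probability at most $2\exp(-1/(2c_i^2\sigma_i))=m^{-\omega(1)}$. Dropping the clip therefore
gives a signed measure within $\ell_1$ distance $m^{-\omega(1)}$ of $\DD_\chi$. Sampling does not
increase this distance, so we may work with the signed measure.

\emph{Cancellation.} Let $A$ be a uniform $\sigma_i$-set and $B$ its $p$-sample. Given $B$, with
$|B|=j$, the set $A\setminus B$ is uniform in the complement of $B$. Hence
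$\Ex[\chi(A)\mid B]=\chi(B)(m-\sigma_i)/(m-j)$. After sampling, the signed measure thus gives a
$j$-set $B$ the mass
\[
\binom mj^{-1}\sum_i\pi_i\,b(\sigma_i,j)\Big(1+c_i\,\chi(B)\,\frac{m-\sigma_i}{m-j}\Big).
\]
We have $|\chi(B)|\le j\le\sigma_L\le m/2$ and $j\,b(\sigma,j)=p\sigma\,b(\sigma-1,j-1)$.
By~\eqref{eq:bias}, the part of the measure that depends on $\chi$ has $\ell_1$ norm at most
\[
2p\sum_{j\ge1}\Big|\sum_ia_i\,b(\sigma_i-1,j-1)\Big| .
\]
The inner sum is the coefficient of $z^{j-1}$ in $P(1+p(z-1))$. Expand $P$ around $1$. Its Taylor
coefficient of order $l$ is zero for $l<L$, and is at most $(2L+1)(SL^2)^l$ in absolute value for all
$l$. So the absolute values of the coefficients of $P(1+p(z-1))$ sum to at most
$(2L+1)\sum_{l\ge L}(2pSL^2)^l$. Since $pSL^2=O((\log m)^{-1/4})$, this is $m^{-\omega(1)}$.
\end{proof}

\subsection{The Hard Distribution}

Let $N$ be the largest even integer not exceeding $\delta\Lambda/4$. Take the graph of
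Proposition~\ref{prop:rs}, with induced matchings $M_1,\dots,M_t$. Replace each of its vertices by a
\emph{block} of $k$ vertices, so that each side has $m:=Nk$ vertices. Since $\log m\le2k^{1/4}$,
Lemma~\ref{lem:hide} applies. Put $d:=1/\delta^2$.

\begin{framed}
\noindent\textbf{One copy of the hard graph.}
\begin{enumerate}
\item \emph{Core.} For each edge of the Ruzsa--Szemer\'edi graph and each vertex $u$ in its left
block, independently add a \emph{star} from $u$ into its right block. With probability $\delta$ the
star is a \emph{decoy} and joins $u$ to the whole block. Otherwise it joins $u$ to a uniform
$d$-subset.
\item \emph{Secret.} Pick $J\in[t]$ uniformly. On each side, take a balanced $\chi$, determined by
$J$, that is $-1$ on all blocks matched by $M_J$.
\item \emph{Anchors.} For each side, add $m/\delta$ new vertices. Their neighborhoods in that side
are independent draws from $\DD_\chi$.
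\end{enumerate}
\end{framed}

A copy is bipartite and has $2m(1+1/\delta)\le n$ vertices. The \emph{skeleton} $\Gamma$ consists of
as many independent copies as fit in $n$ vertices, padded with isolated vertices. Let $n'$ be $m$
times the number of copies, so $n'\ge\delta n/8$. We give each edge of $\Gamma$ a random owner, and
write $\Gamma_i$ for the edges owned by $i$. Each edge $e$ also gets an independent bit $X_e$, equal
to $1$ with probability $1-\delta$. The input is $G:=\{e\in\Gamma:X_e=1\}$.

An edge is \emph{special} if it belongs to a non-decoy star over the secret matching $M_J$ of its
copy.

\begin{claim}\label{clm:gap}
With probability $1-o(1)$, every $(3/2-\eps)$-approximate matching of $G$ has at least $\eps n'/2$
special edges.
\end{claim}
\begin{proof}
Fix the secrets. Since $M_J$ is induced, the non-special edges of a copy are covered by the
following vertices:
\begin{itemize}
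\item the $m$ positive vertices;
\item the at most $2\delta m$ negative vertices outside the blocks of $M_J$;
\item the anchors of degree above one, $2\delta m$ in expectation;
\item the centers of the decoys over $M_J$, at most $\delta m/2$ in expectation.
\end{itemize}
By a Chernoff bound, with probability $1-o(1)$ no matching has more than $(1+5\delta)n'$ non-special
edges.

Next we bound $\MM(G)$ from below. In $\Gamma$, a positive vertex has an anchor of degree one with
probability at least $1-e^{-1/\delta}\ge1-\delta$. For each edge of $M_J$, match its left block
greedily along special edges. Each of the first $\lceil(1-\delta)k\rceil$ vertices finds at least
$\delta k$ free vertices in the right block. It is thus matched with probability at least
$(1-\delta)(1-(1-\delta)^d)\ge(1-\delta)^2$. The part of the resulting matching that survives in $G$
has expected size at least
\[
(1-\delta)\big((1-\delta)+(1-\delta)^3(1/2-\delta)\big)n'\ge(3/2-5\delta)n' .
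\]
The anchor edges and the edges over the secret matchings form $O(n')$ independent stars. Each star
affects the matching number of this subgraph of $G$ by at most one. By McDiarmid's inequality,
$\MM(G)\ge(3/2-6\delta)n'$ with probability $1-o(1)$. Finally,
$\frac{3/2-6\delta}{3/2-\eps}-(1+5\delta)\ge\eps/2$.
\end{proof}

Say that a copy is \emph{exposed} to machine $i$ if, given $\Gamma_i$, the posterior probability of
its actual secret exceeds $2/t$. Let $Q$ be the set of special edges whose copy is not exposed to
their owner.

\begin{claim}\label{clm:posterior}
The expected number of special edges outside $Q$ is $o(n')$. Moreover, every $e\in\Gamma_i$ has
$\Pr[e\in Q\mid\Gamma_i]\le\xi:=8d/(\delta kt)$.
\end{claim}
\begin{proof}
The cores and the owners of their edges are independent of the secrets, the anchor edges and their
owners. So the posterior of a secret $J$ depends only on the set $Y$ of anchor edges of its copy in
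$\Gamma_i$. By Lemma~\ref{lem:hide}, the law of $(J,Y)$ is within total variation distance
$\tau:=(2m/\delta)m^{-2}$ of the product of its marginals. Every exposed outcome is more than twice
as likely under the joint law as under the product. Hence exposure has probability at most
$2\tau=o(1)$. There are at most $dn'$ special edges, and exposure is independent of the core. This
proves the first statement.

For the second, we may assume that $e$ is a core edge, lying over some $M_j$. Given $\Gamma_i$, the
probability that $J=j$ and the copy is not exposed is at most $2/t$. Suppose the star of $e$ has
$l\ge1$ edges in $\Gamma_i$. For either kind of star, their endpoints form a uniform $l$-subset of
the block. By Bayes' rule, the star is a non-decoy with probability at most
\[
\frac{b(d,l)}{\delta\,b(k,l)}\le\frac{(d/k)^l}{\delta\,(1-1/k)^{k}}\le\frac{4d}{\delta k}.
\]
These two events are independent given $\Gamma_i$.
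\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

By Claims~\ref{clm:gap} and~\ref{clm:posterior}, with probability at least $2/3-o(1)\ge1/2$ the
output is a matching of $G$ with at least $\eps n'/3$ edges of $Q$. Fix all coins of the algorithm so
that this remains true.

First consider a coreset of size $s$. The edges reported by machine $i$ depend only on $\Gamma_i$ and
its bits, which say nothing more about $Q$. So the union of the coresets contains at most $k\xi s$
edges of $Q$ in expectation. Hence $k\xi s\ge\eps n'/6$, that is, $s=\Omega(nt)$.

Now consider a protocol with $s$-bit messages $\Pi=(\Pi_1,\dots,\Pi_k)$. Let $W$ denote all the
randomness of the input other than the bits $X_e$. In particular, $W$ determines $Q$ and every
$\Gamma_i$. Order all vertex pairs. For a value $\gamma$ of $\Gamma_i$ and $e\in\gamma$, let
\[
I_{i,e}(\gamma):=I\big(X_e;\Pi_i\mid (X_f)_{f\in\gamma,\,f<e},\ \Gamma_i=\gamma\big),
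\]
measured in bits. By the chain rule, $\sum_{e\in\gamma}I_{i,e}(\gamma)\le s$.

Given $W$, each message is a function of the bits of its own machine, and all bits are independent.
So $I(X_Q;\Pi\mid W)=\sum_iI(X_{Q\cap\Gamma_i};\Pi_i\mid W)$. Expand each term by the chain rule.
Conditioning on further independent bits can only increase the information about $X_e$. Therefore
\begin{equation}\label{eq:info}
I(X_Q;\Pi\mid W)\le\sum_i\Ex\sum_{e\in Q\cap\Gamma_i}I_{i,e}(\Gamma_i)
=\sum_i\Ex\sum_{e\in\Gamma_i}\Pr[e\in Q\mid\Gamma_i]\,I_{i,e}(\Gamma_i)\le k\xi s .
\end{equation}

The left side is the Kullback--Leibler divergence of the law of $(W,\Pi,X_Q)$ from the law in which
$X_Q$ is resampled. Consider the event that the output has at least $\eps n'/3$ edges of $Q$, all
with $X_e=1$. It has probability at least $1/2$ under the first law, and at most
$(1-\delta)^{\eps n'/3}$ under the second. By data processing, the divergence is at least
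$\delta\eps n'/6-1$. With~\eqref{eq:info}, we again get $s=\Omega(nt)$.

The theorem follows, since $t=\Lambda^{\Omega(1/\log\log\Lambda)}$. \qed

\section{A Lower Bound for Vertex Cover}

As in~\cite{AK17,ABBMS}, a coreset for vertex cover may fix vertices that go directly into the
solution.

\begin{definition}\label{def:vc}
Each machine applies the same algorithm, with private coins, to $G^{(i)}$. It obtains a vertex set
$F_i$ and a subgraph $H_i$ with at most $s$ edges. Let $F:=\bigcup_iF_i$. The coreset \emph{succeeds
with ratio $\alpha$} if every edge of $G$ touches $F$ or lies in some $H_i$, and $F$ extends to a
vertex cover of size at most $\alpha\cdot\VC(G)$.
\end{definition}

The first condition says exactly that $F$ together with any vertex cover of $\bigcup_iH_i$ is
feasible. The EDCS coreset of~\cite{ABBMS} has this form, with $\alpha=2+\eps$.

\begin{theorem}\label{thm:vc}
For every $\eps\in(0,1)$ there are $k_0$ and $c>0$ such that the following holds for $k\ge k_0$ and
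large $n$. A coreset that succeeds with ratio $2-\eps$ with probability $1-c$ on every bipartite
graph has size $s\ge cn^2/k$.
\end{theorem}

Suppose that $ks<cn^2$. Let $a:=10^{-3}$, $C:=\lceil\log(6/(a\eps))\rceil$, $k_0:=4C$ and
$\beta:=\frac12(a\eps/6)^24^{-2C}$. We take $c$ small compared to $\beta^2$.

For $\theta\in[0,\pi]$ and $v\in[n]$, put $w_v:=\clip(n\cos(\theta+2\pi v/n))$. All but at most two
vertices have $|w_v|=1$. Let $A:=\{v:w_v>0\}$ and $B:=\{v:w_v<0\}$. A \emph{run} includes each pair
$uv$ independently with probability $q_{uv}:=(-w_uw_v)_+/3$, partitions this bipartite graph at
random, and computes the coresets. A run is \emph{good with side $A$} if $|A\setminus F|\ge\eps n/3$
and $|B\setminus F|<\beta n$, and symmetrically for $B$.

A run is good with probability at least $1-2c$. Indeed, by Chernoff and union bounds, with
probability $1-o(1)$ any $\beta n$ vertices of $A$ and $\beta n$ vertices of $B$ span at least
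$\beta^2n^2/4>ks$ edges. Success then forces one of $A\setminus F$ and $B\setminus F$ to have fewer
than $\beta n$ vertices. It also forces $|V\setminus F|\ge\eps n/2$, since $\VC(G)\le n/2$.

A \emph{double run} has $2k$ disjoint parts, and each pair $uv$ lies in any given part with
probability $q_{uv}/k$. Any $k$ of the parts form a run.

\begin{claim}\label{clm:double}
With probability at least $0.99$, the two halves of a double run are good with the same side.
\end{claim}
\begin{proof}
By symmetry, we may first fix the parts and their sets $F_1,\dots,F_{2k}$, and then choose the halves
at random. Call the fixed outcome \emph{ambiguous} if, for each of the two sides, a random half is
good with that side with probability at least $a$.

Consider an ambiguous outcome. Then $\Ex|A\setminus F|\ge a\eps n/3$. A vertex that lies in more than
$C$ of the sets $F_j$ is outside $F$ with probability at most $2^{-C}\le a\eps/6$. So at least
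$a\eps n/6$ vertices of $A$ lie in at most $C$ of the sets, and the same holds for $B$. Two such
vertices are both outside $F$ with probability at least $4^{-2C}$, as $k\ge4C$. Hence
$\Ex\big[|A\setminus F|\cdot|B\setminus F|\big]\ge2\beta n^2$. In a good run this product is below
$\beta n^2$, so a random half fails to be good with probability at least $\beta$.

Ambiguous outcomes therefore have probability at most $2c/\beta$. For any other outcome, the halves
are good with different sides with probability at most $2a$. The total failure probability is at
most $2c/\beta+2a+4c\le0.01$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vc}]
Take two independent runs with the same $\theta$, and build a third as follows. A pair $uv$ used by
neither run is included with probability $q_{uv}/(1-q_{uv})^2\le1$, in a uniform part. The third run
forms a double run with each of the first two. By Claim~\ref{clm:double}, the two independent runs
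are good with the same side with probability at least $0.98$. So for every $\theta$, one fixed side
occurs with probability at least $0.98$.

Let $f(\theta):=\Ex\clip\big(\sum_{v\notin F}w_v\big)$. The clipped sum is $1$ in a good run with
side $A$, and $-1$ in a good run with side $B$. Thus $|f(\theta)|\ge0.96$ for all $\theta$. But $f$
is continuous. Moreover, passing from $\theta=0$ to $\theta=\pi$ negates $w$ and leaves the law of a
run unchanged, so $f(\pi)=-f(0)$. Hence $f$ has a zero, a contradiction.
\end{proof}

\end{document}
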